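\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ew}{\mathrm E_o}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L^\lambda}
\newcommand{\w}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Ah}{A_{\rm hom}}

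\begin{document}

\title[Einstein relation on degenerate networks]{The Einstein relation for random walks on percolation clusters and on degenerate networks with unbounded-range jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Einstein relation for the biased random walk on the supercritical percolation cluster of $\Z^d$, for all $d\ge2$ and all $p>p_c$: the derivative of the velocity at zero bias equals the diffusivity of the unbiased walk.

This follows from a theorem on random networks in $\R^d$ that may be degenerate, have jumps of any length, and have an infinite range of dependence. It covers i.i.d.\ conductances with an arbitrary lower tail and Mott variable-range hopping in $d\ge2$. In this generality the relation is stated as a quenched $L^1$ estimate in which time tends to infinity before the bias tends to zero.

The proof does not use regeneration times. It combines detours of small resistance, lattice animal bounds, a spectral inequality and an approximation of solenoidal fields by quasi-local ones.
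\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A particle in a disordered medium can be probed in two ways. Left alone, it diffuses with some covariance matrix $\Sigma$. Pulled by a weak field $\la\ell$, it drifts with some velocity $v(\la)$. The Einstein relation predicts that the first experiment determines the outcome of the second:
\begin{equation}\label{ER}
 v(\la)=\la\,\Sigma\ell+o(\la)\qquad\text{as }\la\downarrow0 .
\end{equation}

For times of order $\la^{-2}$, a version of \eqref{ER} follows from the invariance principle and Girsanov's formula \cite{LR94}. In \eqref{ER} itself, time tends to infinity first, so the walk meets arbitrarily atypical regions. In a degenerate medium the field turns such regions into traps. On the supercritical percolation cluster the velocity is positive for small $\la$, but traps make it vanish for large $\la$ \cite{BGP03,Szn03}.

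Under uniform ellipticity, \eqref{ER} was proved for two-valued conductances in $d\ge3$ by Komorowski and Olla \cite{KO05}, for reversible diffusions with a finite range of dependence by Gantert, Mathieu and Piatnitski \cite{GMP12}, and for i.i.d.\ conductances by Gantert, Guo and Nagel \cite{GGN17}. Mathieu and Piatnitski \cite{MP18} treated the response of other observables. Bou-Rabee and Xu \cite{BX26} recently gave a quantitative version for diffusions. Without ellipticity, the results we know of need a tree or a one-dimensional geometry. They concern Galton--Watson trees \cite{BHOZ13}, percolation on a ladder \cite{GMM19} and Mott hopping on the line \cite{FGS19}. To our knowledge, \eqref{ER} has remained open for the percolation cluster of $\Z^d$ and for Mott hopping in $d\ge2$. See \cite{BF16} for a survey of biased walks.

In this paper we prove \eqref{ER} on the percolation cluster (Corollary \ref{cor:perc}). We deduce it from Theorem \ref{thm:ER}, which also applies to Mott hopping (Corollary \ref{cor:mott}).

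Our starting point is the homogenization theory of Flegel, Heida and Slowik \cite{FHS19}. They replace ellipticity by a moment bound on the resistance of a good path between neighboring sites. They then identify the limit by testing against dense families of potential and solenoidal fields whose spatial averages converge. We follow this scheme with averages along the biased trajectory in place of spatial averages. The paths, which we call detours, enter three times. They carry current to infinity, and so bound the time spent at a vertex. They move an observable onto its block average. Finally, they produce a dense family of quasi-local solenoidal fields.

What replaces regeneration is the following observation. Apart from a trapping factor, the walk spends a time of order at most $1/\la$ at each vertex it visits, and its range lies in a connected set. Blocks of side $\la^{-1/2}$ are so rarely atypical that no large connected set contains many of them. The crude bound on the occupation times is therefore enough.

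Several other ingredients are borrowed. Splitting a current into a gradient and a remainder that is controlled by the Dirichlet form is the idea of Varadhan's non-gradient method \cite{Var93,KL99}. Loulakis \cite{Lou02} used entropy estimates to prove an Einstein relation for a tagged particle. Resistance bounds for biased walks appear in \cite{BGP03,Fri13}, the decomposition into a backbone and holes in \cite{BP07}, and the covering argument for lattice animals in \cite{CGGK93}.

\subsection{Model and notation}

Let $d\ge2$, $B_k=[-k,k]^d\cap\Z^d$ and $Q_z=z+[0,1)^d$ for $z\in\Z^d$. We call $Q_z$ a \emph{cell}. The environment is generated by i.i.d.\ marks $\xi=(\xi_z)_{z\in\Z^d}$ in a standard Borel space, with law $\PP$ and shifts $\tau_z$. Let $\mathcal F_k=\sigma(\xi_z:z\in B_k)$, and let $\xi^k$ arise from $\xi$ by resampling the marks outside $B_k$. A random element $O$ is \emph{finitary} if
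\[
 \PP\big(O(\xi)\ne O(\xi^k)\big)=O(k^{-M})\qquad\text{for every }M .
\]
All objects below are \emph{covariant}: translating the marks by $z\in\Z^d$ translates the object by $z$.

A \emph{network} consists of a locally finite vertex set $\V\subset\R^d$ and conductances $\w_{xy}=\w_{yx}\ge0$ for distinct $x,y\in\V$. Its edges are the pairs with $\w_{xy}>0$. We put $\V_z=\V\cap Q_z$ and $n(z)=|\V_z|$. Fix a unit vector $\ell\in\R^d$. The biased walk $X$ has generator
\begin{equation}\label{gen}
 \LL f(x)=\sum_y\w_{xy}\,e^{\la\ell\cdot(y-x)}\big(f(y)-f(x)\big),
\end{equation}
and $\Ew$ is its expectation for fixed $\xi$ when $X_0=o\in\V$.

A \emph{system of detours} consists of
\begin{itemize}
\item a set $\B\subset\V$, the \emph{backbone}, and an \emph{anchor} $[z]\in\B$ for each $z\in\Z^d$;
\item paths $\gamma_{z,i}$ from $[z]$ to $[z+e_i]$, for $i=1,\dots,d$;
\item paths $\gamma_x$ from $x$ to $[z]$, for $x\in\V_z$.
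\end{itemize}
Paths are self-avoiding, use edges of the network, and may be trivial. In particular the network is connected. A \emph{hole} $H$ is a connected component of $\V\setminus\B$, and $\partial H\subset\B$ is the set of its neighbors. Let $\rho(z)$ be the radius of the smallest closed ball around $z$ that contains $Q_z$, the paths $\gamma_{z,i}$ and $\gamma_x$ ($x\in\V_z$), and $H\cup\partial H$ for every hole $H$ that meets $Q_z$. With $R(\gamma)=\sum_{e\in\gamma}\w_e^{-1}$ we set
\[
 \nu(z)=1+\sum_{i=1}^dR(\gamma_{z,i})+\sum_{x\in\V_z\cap\B}R(\gamma_x).
\]

\begin{ass}\label{ass}
There are a system of detours and $\kappa>0$ with the following properties.
\begin{enumerate}
\item[(a)] There is a finitary random element $\eta_0$, the \emph{label}, that determines $\V_0$, $\V_0\cap\B$, $\rho(0)$, and the paths $\gamma_{0,i}$ and $\gamma_x$ $(x\in\V_0)$ with their conductances. The conductances between $\V_0$ and $\V_z$ are determined by $\eta_0$ and $\eta_z=\eta_0\circ\tau_z$.
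\item[(b)] The variable $\sum_{x\in\V_0}\big(1+\sum_y\w_{xy}e^{2\kappa|y-x|}\big)$ has moments of all orders.
\item[(c)] The variable $\nu(0)$ has moments of all orders, and $\EE[e^{\kappa\rho(0)}]<\infty$.
\end{enumerate}
\end{ass}

For $\V=\B=\Z^d$, the variable $\nu$ plays the role of the weight $\nu_l$ in \cite{FHS19}. No lower bound is imposed on the conductances in holes. From now on Assumption \ref{ass} is in force, $0<\la\le\kappa/4$, and
\[
 \theta(x)=1+\sum_y\w_{xy}e^{\kappa|y-x|}.
\]
Constants $c,C$ are deterministic and independent of $\la$ and $t$. Constants $C'$ may depend on $\xi$, $o$ and $\la$, but not on $t$.

\subsection{Stationary fields}

A random variable $F$ defines the stationary field $F(z)=F\circ\tau_z$. We also regard it as a function on $\V$ that is constant on each $\V_z$. For a function $F$ on $\V$ we write
\[
 \bar F(z)=\sum_{x\in\V_z}F(x),\qquad\langle F\rangle=\EE[\bar F(0)].
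\]
For antisymmetric functions $\psi,\psi'$ on the edges, let
\[
 \dv(\w\psi)(x)=\sum_y\w_{xy}\psi(x,y),\qquad
 \Gamma(\psi,\psi')(x)=\sum_y\w_{xy}\psi(x,y)\psi'(x,y),
\]
and $\Gamma(\psi)=\Gamma(\psi,\psi)$. The scalar product $(\psi,\psi')=\langle\Gamma(\psi,\psi')\rangle$ defines a Hilbert space $L^2_{\rm cov}$ of covariant fields, with norm $\|\cdot\|$.

Let $L^2_{\rm pot}$ be the closure of the gradients $\nabla\chi(x,y)=\chi(y)-\chi(x)$ of bounded covariant functions, and let $\Pi$ be the orthogonal projection onto it. By stationarity, $(\psi,\nabla\chi)=-2\langle\chi\dv(\w\psi)\rangle$. Hence the orthogonal complement $L^2_{\rm sol}$ consists of the fields with $\dv(\w\psi)=0$. With $z_p(x,y)=p\cdot(y-x)$, define
\begin{equation}\label{Ahom}
 p\cdot\Ah p'=(z_p-\Pi z_p,\,z_{p'}),\qquad\Sigma=\Ah/\langle1\rangle .
\end{equation}
This is the classical variational formula for the limiting covariance of the unbiased walk \cite{DFGW89}. Quenched invariance principles for our examples are in \cite{ABDH13,CFP13}.

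Time averages are measured by the seminorm
\[
 \av F=\operatorname*{ess\,sup}_\xi\ \sup_{o\in\V}\ \limsup_{t\to\infty}\ \frac1t\,\Ew\bigg|\int_0^tF(X_s)\,ds\bigg| ,
\]
which depends on $\la$. Clearly $\av F\le\av G$ if $|F|\le G$.

\begin{defn}\label{def:Q}
Let $F=(F_\la)$ be a family of random variables or random arrays. Let $\|F\|_q$ be the $L^q(\PP)$-norm of its $\ell^2$-norm. For $s\in\{0,1\}$ we write $F\in\Q^s$ if, for all $q,M<\infty$,
\[
 \limsup_{\la\downarrow0}\Big(\|F_\la\|_q+\sup_{k\ge1}\,(\la^sk)^M\|F_\la(\xi)-F_\la(\xi^k)\|_q\Big)<\infty .
\]
Elements of $\Q^0$ are called \emph{quasi-local}. A function $F$ on $\V$ is identified with the array $(F(x))_{x\in Q_0}$, and a field $\psi$ with the array $(\sqrt{\w_{xy}}\,\psi(x,y))_{x\in Q_0,\,y\in\R^d}$. Both arrays vanish off the network.
\end{defn}

Thus $\Q^0\subset\Q^1$, and elements of $\Q^1$ are essentially determined by the marks within distance $1/\la$. We omit the index $\la$.

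\section{Main results}

\subsection{Einstein relation and linear response}

\begin{thm}\label{thm:ER}
Let Assumption \ref{ass} hold. Then $\Sigma$ is positive definite. For every $\eps>0$ there is $\la_\eps>0$ such that, for each $\la\in(0,\la_\eps]$, $\PP$-a.s.\ and for every $o\in\V$,
\begin{equation}\label{main}
 \limsup_{t\to\infty}\ \Ew\Big|\frac{X_t}t-\la\Sigma\ell\Big|\le\eps\la .
\end{equation}
\end{thm}

We prove this theorem at the end of Section \ref{sec:proof}. It rests on the following description of time averages at small bias.

\begin{thm}\label{thm:resp}
Let Assumption \ref{ass} hold and let $\la\downarrow0$.
\begin{enumerate}
\item[(i)] For every quasi-local function $F$ on $\V$, we have $\av{F-\langle F\rangle/\langle1\rangle}\to0$.
\item[(ii)] For every quasi-local field $\psi$ that does not depend on $\la$,
\[
 \av{\dv(\w\psi)+\la\,(\Pi\psi,z_\ell)/\langle1\rangle}=o(\la).
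\]
\end{enumerate}
\end{thm}

\begin{remark}
We do not prove that $X_t/t$ converges for fixed $\la$. Whenever it converges in probability to a constant $v(\la)$, Fatou's lemma turns \eqref{main} into \eqref{ER}. In any case, \eqref{main} shows that the mean displacement in direction $\ell$ grows linearly for small $\la$. Our argument gives no rate in \eqref{ER}.
\end{remark}

\begin{remark}
The exponential moment in Assumption \ref{ass}(c) cannot be replaced by a stretched exponential one. Take $\Z^d$ with unit conductances and $\ell=e_1$. Attach to each $z$ a dead end with unit conductances and vertices $z+U_z+je_1$, $1\le j\le h_z$. Here the $U_z$ are uniform in $Q_0$, $\PP(h_z>j)=e^{-\sqrt j}$, and all these variables are independent. With $\B=\V$ all other hypotheses hold, and $\Ah\ge2\,\mathrm{Id}$.

The lattice steps of $X$ form a biased simple random walk, which visits new sites at a positive rate. The times from the first visits to the next lattice step are i.i.d.\ under the averaged law. Their mean is at least $c\,\EE[e^{2\la h_0}]=\infty$. Hence $X_t/t\to0$ almost surely for every $\la>0$.
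\end{remark}

\subsection{Percolation clusters and variable-range hopping}

Let $Z$ be the jump chain of $X$, that is, the discrete-time walk with transition probabilities proportional to $\w_{xy}e^{\la\ell\cdot(y-x)}$. At $\la=0$ its limiting covariance is $\Sigma_{\rm disc}=\Ah/\langle\pi\rangle$, where $\pi(x)=\sum_y\w_{xy}$.

For Bernoulli percolation with $p>p_c(d)$ and small $\la$, there is a deterministic $v(\la)$ such that $Z_k/k\to v(\la)$ almost surely, given that the starting point $0$ is in the infinite cluster \cite{Szn03}. The same holds for positive i.i.d.\ conductances \cite{Fri13}.

\begin{cor}\label{cor:perc}
Let the nearest-neighbor bonds of $\Z^d$, $d\ge2$, carry i.i.d.\ conductances with moments of all positive orders and $\PP(\w_e>0)>p_c(d)$. Let $\V$ be the infinite cluster of positive bonds. Then Theorems \ref{thm:ER} and \ref{thm:resp} apply. If the conductances are Bernoulli variables, or if they are almost surely positive, then
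\[
 \lim_{\la\downarrow0}\frac{v(\la)}\la=\Sigma_{\rm disc}\,\ell .
\]
\end{cor}

\begin{cor}\label{cor:mott}
Let $\V$ be a homogeneous Poisson process in $\R^d$, $d\ge2$, with i.i.d.\ energy marks $E_x$. Let
\[
 \w_{xy}=\exp\big(-|x-y|-u(E_x,E_y)\big)
\]
with $u$ bounded, measurable and symmetric. Then Theorems \ref{thm:ER} and \ref{thm:resp} apply, for every intensity.
\end{cor}

Mott's model is the case $u(E,E')=\beta(|E|+|E'|+|E-E'|)$ with marks in $[-1,1]$ and any $\beta>0$. We prove both corollaries in Section \ref{sec:cor}.

\section{Inequalities}

Let $\len_t$ be the sum of $1+|X_s-X_{s-}|$ over the jumps up to time $t$. Its compensator is at most $C\int_0^t\theta(X_s)\,ds$. By Assumption \ref{ass}(b) and the Borel--Cantelli lemma, $\theta(x)\le C'(1+|x|)$. Gronwall's lemma, applied to the walk stopped after finitely many jumps, shows that there is no explosion and that
\begin{equation}\label{len}
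 \Ew[\len_t]\le C\,\Ew\int_0^t\theta(X_s)\,ds<\infty .
\end{equation}

\subsection{Occupation times}

For a stationary field $F$ put
\[
 F^\sharp(z)=\sum_{w\in\Z^d}|F(w)|\,\one\{|w-z|\le\rho(w)+\sqrt d\}.
\]
This sum includes every cell whose detours or holes reach $Q_z$. Almost surely it has finitely many terms. Choose $\hat e\in\{\pm e_1,\dots,\pm e_d\}$ with $\hat e\cdot\ell\ge d^{-1/2}$. Let $G(x,y)$ be the expected total time spent at $y$ by the walk started at $x$.

\begin{lem}\label{lem:green}
\begin{enumerate}
\item[(i)] For $x\in\B\cap Q_z$,
\[
 G(x,x)\le g(z):=C\sum_{j\ge0}e^{-2\la j/\sqrt d}\,\big(\nu e^{2\la\rho}\big)(z+j\hat e).
\]
\item[(ii)] For every function $F\ge0$ on $\V$,
\[
 \Ew\int_0^t(F\one_{\V\setminus\B})(X_s)\,ds\le C'+\Ew\int_0^t\big(\one_\B\,(\bar Fe^{4\la\rho})^\sharp\big)(X_s)\,ds .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The jump rates are $c_{xy}/m(x)$, where $m(x)=e^{2\la\ell\cdot x}$ and $c_{xy}=\w_{xy}e^{\la\ell\cdot(x+y)}$ is symmetric. Hence $G(x,x)/m(x)$ is the effective resistance from $x$ to infinity for the conductances $c$. It is at most the resistance of the route that follows $\gamma_x$ and then the detours through $[z],[z+\hat e],[z+2\hat e],\dots$. This route tends to infinity, because $\rho(z+j\hat e)=O(\log j)$. An edge $e$ on a detour of the cell $w=z+j\hat e$ satisfies
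\[
 m(x)/c_e\le C\,\w_e^{-1}e^{-2\la j/\sqrt d+2\la\rho(w)}.
\]
Summing over the route proves (i).

For (ii), let $u_t(y)$ be the expected time spent at $y$ before time $t$. Let $G_H$ be the Green function of the walk killed on leaving the finite hole $H$. Decomposing according to the jumps into $H$, we get for $y\in H$
\[
 u_t(y)\le G_H(o,y)+\sum_{y'\in\partial H}u_t(y')\sum_{x\in H}\frac{c_{y'x}}{m(y')}\,G_H(x,y).
\]
By reversibility, the inner sum equals
\[
 \frac{m(y)}{m(y')}\sum_{x\in H}G_H(y,x)\frac{c_{xy'}}{m(x)}\le\frac{m(y)}{m(y')},
\]
since the last sum is the probability that the walk from $y$ leaves $H$ at $y'$. If $y\in Q_w$, then $m(y)/m(y')\le e^{4\la\rho(w)}$. Multiply by $F(y)$ and sum over $y$. The terms $G_H(o,y)$ vanish unless $H$ contains $o$, so they contribute a constant $C'$.
\end{proof}

\subsection{A spectral inequality}

The next estimate shows that the time average of a divergence is of order $\la$.

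\begin{prop}\label{prop:spec}
If $\psi\in L^2_{\rm cov}$ and $\av{\Gamma(\psi)}$ and $\av\theta$ are finite, then
\[
 \av{\dv(\w\psi)}\le C\la\,\av{\Gamma(\psi)}^{1/2}\,\av\theta^{1/2}.
\]
\end{prop}

\begin{proof}
Let $f$ have finite support and put $\mathcal E(f)=\frac12\sum_{x,y}\w_{xy}\nabla f(x,y)^2$. For $\beta>0$, antisymmetry and Young's inequality give
\[
 \beta\Big|\sum_x\dv(\w\psi)f^2\Big|\le\beta\sum_{x,y}\w_{xy}|\psi|\,|\nabla f|\,|f(x)|\le\tfrac12\mathcal E(f)+\beta^2\sum_x\Gamma(\psi)f^2 .
\]
In the same way,
\[
 \sum_xf\,\LL f=-\mathcal E(f)+\sum_{x,y}\w_{xy}(e^{\la z_\ell}-1)f(x)\nabla f\le-\tfrac12\mathcal E(f)+C_0\la^2\sum_x\theta f^2 .
\]
Set $U_\pm=\pm\beta\dv(\w\psi)-\beta^2\Gamma(\psi)-C_0\la^2\theta$. Then $\sum_xf(\LL+U_\pm)f\le0$. So on every finite set, with zero Dirichlet conditions, $\LL+U_\pm$ generates a contraction semigroup on $\ell^2$.

The function $h(x)=(1+|x|)^{-d}$ lies in $\ell^2(\V)$ almost surely. By the Feynman--Kac formula and monotone convergence in the finite set,
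\[
 \Ew\Big[e^{\int_0^tU_\pm(X_s)ds}\,h(X_t)\Big]\le\|h\|_{\ell^2(\V)} .
\]
We add the two inequalities and apply Jensen's inequality. This yields
\[
 \beta\,\Ew\Big|\int_0^t\dv(\w\psi)(X_s)\,ds\Big|\le\Ew\int_0^t\big(\beta^2\Gamma(\psi)+C_0\la^2\theta\big)(X_s)\,ds+d\log\big(1+\Ew|X_t|\big)+C'.
\]
By \eqref{len}, the logarithm is $O(\log t)$. Divide by $\beta t$, let $t\to\infty$, and optimize in $\beta$.
\end{proof}

\section{Analytic tools}

\subsection{Quasi-local functions}

We call an object \emph{local} if its restriction to $Q_0$ is a function of $(\eta_w,\xi_w)_{w\in B_r}$ for some fixed $r$. For a random variable $F$ we put $F_j=\EE[F\mid\mathcal F_{2^j}]$ for $j\ge0$, and $F_{-1}=0$. By Jensen's inequality,
\begin{equation}\label{mart}
 \|F-F_j\|_q\le\|F(\xi)-F(\xi^{2^j})\|_q\qquad(j\ge0).
\end{equation}

\begin{lem}\label{lem:rules}
Let $s\in\{0,1\}$.
\begin{enumerate}
\item[(i)] The class $\Q^s$ is closed under sums. For random variables and functions on $\V$, it is closed under products and absolute values. It is also preserved by $F\mapsto\bar F$ and $(\psi,\psi')\mapsto\Gamma(\psi,\psi')$.
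\item[(ii)] A local family with $\limsup_{\la\downarrow0}\|F\|_q<\infty$ for all $q$ is quasi-local. So are $\theta$, $z_p$, and $\nabla\chi$ for bounded local $\chi$.
\item[(iii)] If a random variable $F$ is in $\Q^s$, then so is $F^\sharp$. Moreover $\|F^\sharp\|_q\le C_q\|F\|_{2q}$.
\item[(iv)] Let $K_\la$ be deterministic kernels such that $\sum_w|K_\la(w)|(1+\la|w|)^M$ is bounded in $\la$ for every $M$. If $F\in\Q^1$, then $\sum_wK_\la(w)F(w)\in\Q^1$.
\item[(v)] Let $F\in\Q^0$ be centered, $L=\lceil\la^{-1/2}\rceil$ and $S=|B_L|^{-1}\sum_{w\in B_L}F(w)$. Then $LS\in\Q^1$.
\end{enumerate}
\end{lem}

In particular $n$, $\nu$, $e^{2\la\rho}$ and $e^{4\la\rho}$ are quasi-local.

\begin{proof}
Part (i) follows from the Cauchy--Schwarz and H\"older inequalities, since $n$ has all moments.

If $w\in B_{k/2}$, then $\xi$ and $\xi^k$ agree on $w+B_{k/2}$. Comparing both with a configuration resampled outside $w+B_{k/2}$ gives
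\begin{equation}\label{shift}
 \|F(w)(\xi)-F(w)(\xi^k)\|_q\le2\,\|F(\xi)-F(\xi^{\lfloor k/2\rfloor})\|_q .
\end{equation}
The same argument applies to the probability that $\eta_w$ changes. Hence, for every $M$, all labels in $B_{k/2}$ are unchanged except on an event of probability $O(k^{-M})$. H\"older's inequality now gives the first claim of (ii). For $\theta$, $z_p$ and $\nabla\chi$ we also use that the edges from $Q_0$ to cells outside $B_{k/2}$ contribute $O(e^{-ck})$ in every $L^q$, by Assumption \ref{ass}(b).

In (iii), the $w$-th term of $F^\sharp(0)$ has $L^q$-norm at most $C\|F\|_{2q}e^{-c|w|}$. This proves the norm bound and disposes of the terms with $w\notin B_{k/2}$. For $w\in B_{k/2}$, H\"older's inequality and \eqref{shift} bound the effect of resampling by $Ce^{-c|w|}(\la^sk)^{-M}+Ck^{-M-d}$, which we sum over $w$.

In (iv), the kernel has mass $O((\la k)^{-M})$ outside $B_{k/2}$. Inside we use \eqref{shift}.

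For (v), write $F=\sum_{j\ge0}(F_j-F_{j-1})$. Each summand is centered, and its translates along a residue class modulo $2^{j+1}+1$ are independent. For $q\ge2$, the Marcinkiewicz--Zygmund inequality and \eqref{mart} give
\[
 \|S\|_q\le C_q|B_L|^{-1/2}\sum_j2^{jd}\|F_j-F_{j-1}\|_q\le C/L .
\]
This also settles the resampling bound for $k\le1/\la$. For $k>1/\la$ and small $\la$ we have $2L\le k$. Then \eqref{shift} gives $L\|S(\xi)-S(\xi^k)\|_q\le Ck^{-M}$.
\end{proof}

\subsection{An ergodic bound on connected sets}

Let $q_0=4d+8$ and
\[
 \tn F=\sum_{j\ge0}2^{j(d+2)}\|F_j-F_{j-1}\|_{q_0}.
\]
By \eqref{mart},
\begin{equation}\label{Qnorm}
 \tn F=O(\la^{-d-2})\qquad\text{for }F\in\Q^1 .
\end{equation}

\begin{lem}\label{lem:animal}
There is $C=C(d)$ such that, if $\tn F<\infty$, then $\PP$-a.s.
\[
 \sum_{z\in\Lambda}|F(z)|\le C\,\tn F\,|\Lambda|+C'
\]
for all finite connected sets $\Lambda\subset\Z^d$ that contain $0$.
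\end{lem}

\begin{proof}
Let $D\in\mathcal F_k$ have probability at most $p\le1$, and let $k,m,r\ge1$. We claim that, with probability at least $1-(2k+1)^de^{-r}$, every connected $\Lambda\ni0$ of size $m$ satisfies
\begin{equation}\label{count}
 \#\{z\in\Lambda:\tau_z\xi\in D\}\le Ck^d(mp^{1/d}+r).
\end{equation}
Tile $\Z^d$ by cubes of side $K=\lceil p^{-1/d}\rceil$. A tour of a spanning tree of $\Lambda$ has fewer than $2m$ steps, and any $K$ consecutive steps meet at most $3^d$ cubes. So $\Lambda$ is covered by a connected family of $N=\lceil C(m/K+r)\rceil\ge r$ cubes that includes the cube of $0$. There are at most $e^{C_1N}$ such families.

Fix a family and a residue class modulo $2k+1$. The number $Y$ of sites $z$ in both with $\tau_z\xi\in D$ is binomial, with mean at most $NK^dp\le2^dN$. Thus $\EE[e^Y]\le e^{2^{d+1}N}$, and $\PP(Y>C_2N)\le e^{-(C_1+1)N}$ for a suitable $C_2$. A union bound proves the claim.

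Now let $Y_j=|F_j-F_{j-1}|$, $a_j=\|Y_j\|_{q_0}$ and $T_j=m^{1/4}2^j$. By Markov's inequality, except on an event of probability $Cm^{-2}$, we have $Y_j(z)\le T_ja_j$ for all $j$ and all $z\in B_m$. In that case, on $B_m$,
\[
 Y_j\le a_j\Big(1+\sum_{i\ge0:\,2^i\le T_j}2^{i+1}\one\{Y_j>2^ia_j\}\Big).
\]
Apply \eqref{count} to each of these events, with $k=2^j$, $p=2^{-iq_0}$ and $r=\sqrt m+(d+1)j$. The total failure probability is at most $C\log(2m)e^{-\sqrt m}$. Otherwise, since $q_0/d\ge4$,
\[
 \sum_{z\in\Lambda}Y_j(z)\le Ca_j2^{jd}(m+T_jr)\le Ca_j2^{j(d+2)}m .
\]
Sum over $j$. By the Borel--Cantelli lemma the resulting bound holds for all large $m$. The finitely many remaining sets are absorbed in $C'$.
\end{proof}

\subsection{Potential and solenoidal fields}

For a path or cycle $\gamma$, let $I_\gamma$ be the unit flow along it and $\psi(\gamma)=\sum_{e\in\gamma}\psi(e)$. If $J=\sum_\gamma\alpha_\gamma I_\gamma$, then Minkowski's inequality gives
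\begin{equation}\label{flow}
 \Big(\sum_{x\in\V_z}\Gamma(J/\w)(x)\Big)^{1/2}\le\sum_{\gamma\text{ meets }Q_z}|\alpha_\gamma|\sqrt{2R(\gamma)}.
\end{equation}

\begin{prop}\label{prop:dense}
The gradients of bounded local functions are dense in $L^2_{\rm pot}$. The quasi-local solenoidal fields are dense in $L^2_{\rm sol}$. The matrix $\Ah$ is positive definite.
\end{prop}

\begin{proof}
Let $\chi$ be bounded and covariant. List $\V_0=\{x_1,\dots,x_n\}$ in lexicographic order and set $\chi_k(x_j)=\EE[\chi(x_j)\one\{j\le n\}\mid\mathcal F_k]$. Extended by covariance, $\chi_k$ is local and converges to $\chi$ boundedly and almost surely. By dominated convergence, $\nabla\chi_k\to\nabla\chi$ in $L^2_{\rm cov}$.

We use two kinds of divergence-free flows. The first is $J_i=\sum_zI_{\gamma_{z,i}}$. By \eqref{flow}, the array of $J_i/\w$ has norm at most $\sqrt2\,\nu^\sharp$. This array is finitary, because a detour of a cell outside $B_{k/2}$ reaches $Q_0$ only with probability $O(e^{-ck})$. So $J_i/\w$ is quasi-local. The bound \eqref{flow} also holds for $\sum_z|I_{\gamma_{z,i}}|$. Hence, for $\psi\in L^2_{\rm cov}$, the variable $\psi(\gamma_{0,i})$ is integrable, and by stationarity
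\begin{equation}\label{mean}
 (\psi,J_i/\w)=2\,\EE[\psi(\gamma_{0,i})].
\end{equation}
For $\psi=z_p$ the right side is $2p_i$. As $J_i/\w\in L^2_{\rm sol}$, this gives $2|p_i|\le\|z_p-\Pi z_p\|\,\|J_i/\w\|$. So $\Ah$ is positive definite.

For the second kind, fix $K,j,k\in\mathbb N$. List lexicographically the finitely many simple cycles of the network that lie in $[-K,K]^d$ and have resistance at most $K$. Let $\gamma$ be the $j$-th one, with $I_\gamma=0$ if there is none. Let $\alpha$ be bounded and $\mathcal F_k$-measurable, and let $J$ be the covariant sum of all translates of $\alpha I_\gamma$. Then $J/\w$ is local, its array is bounded by \eqref{flow}, and $(\psi,J/\w)=2\,\EE[\alpha\,\psi(\gamma)]$.

Let $\psi\in L^2_{\rm sol}$ be orthogonal to the fields of both kinds. We must show that $\psi=0$. Since $K,j,k,\alpha$ are arbitrary, $\psi$ sums to zero along every cycle. So $\psi=\nabla\Psi$ for a function $\Psi$ on $\V$ with $\Psi([0])=0$. By \eqref{mean}, the stationary increments $\Psi([z+e_i])-\Psi([z])$ are integrable and centered. The $L^1$ ergodic theorem, applied in each coordinate direction, yields $\EE|\Psi([z])|=o(|z|)$. The law of $\max_{x\in\V,\,|x-z|\le K}|\Psi(x)-\Psi([z])|$ does not depend on $z$. Therefore, for all $K,\delta>0$,
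\begin{equation}\label{sublin}
 \sup_{|z|\le N}\PP\Big(\max_{x\in\V,\,|x-z|\le K}|\Psi(x)|>\delta N\Big)\to0\qquad(N\to\infty).
\end{equation}

Let $\zeta(x)=(1-|x|/N)_+$, and let $T$ be $\Psi$ truncated at $\pm\delta N$. Testing $\dv(\w\psi)=0$ with $\zeta T$ gives
\[
 \sum_{x,y}\w_{xy}\,\psi\,\nabla T\;\frac{\zeta(x)+\zeta(y)}2=-\sum_{x,y}\w_{xy}\,\psi\,\nabla\zeta\;\frac{T(x)+T(y)}2 .
\]
The right side is at most $2\delta\sum_{|x|\le N}\sum_y\w_{xy}|\psi||y-x|$, whose expectation is at most $C\delta N^d\|\psi\|$. On the left all terms are nonnegative, and $\psi\nabla T=\psi^2$ wherever the truncation is inactive. By \eqref{sublin} and stationarity, the expectation of the left side is at least $cN^d(\|\psi\|^2-o(1))$. Thus $\|\psi\|^2\le C\delta\|\psi\|$ for every $\delta>0$, and $\psi=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:resp}(i)}

We begin with an a priori bound.

\begin{prop}\label{prop:apriori}
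If $b\ge0$ is a random variable in $\Q^1$, then $\av b=O(\la^{-\eps})$ for every $\eps>0$.
\end{prop}

\begin{proof}
The expected time spent at $x$ before time $t$ is at most $G(x,x)$ times the probability of visiting $x$ by time $t$. Together with Lemma \ref{lem:green}, this gives
\[
 \Ew\int_0^tb(X_s)\,ds\le C'+\Ew\sum_{z:\,Q_z\text{ visited by time }t}\beta(z),\qquad\beta=n\,g\,\big(b+(nb\,e^{4\la\rho})^\sharp\big).
\]
By Lemma \ref{lem:rules}, $\la g$ and hence $\la\beta$ lie in $\Q^1$. By \eqref{Qnorm}, $\tn\beta\le C\la^{-d-3}$ for small $\la$. The visited cells lie in a connected subset of $\Z^d$ that contains $0$ and has at most $C'+C\len_t$ points. Lemma \ref{lem:animal} therefore yields
\begin{equation}\label{crude}
 \Ew\int_0^tb(X_s)\,ds\le C'+C\la^{-d-3}\,\Ew[\len_t].
\end{equation}
Take $b=\bar\theta^2$. By \eqref{len} and the Cauchy--Schwarz inequality,
\[
 \Ew[\len_t]^2\le Ct\big(C'+C\la^{-d-3}\Ew[\len_t]\big).
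\]
Hence $\limsup_t\Ew[\len_t]/t\le C\la^{-d-3}$. Now \eqref{crude} gives $\av b=O(\la^{-2d-6})$ for every nonnegative $b\in\Q^1$. The exponent does not depend on $b$, and $b^m\in\Q^1$ for each $m\in\mathbb N$. The claim follows from $\av b\le\av{b^m}^{1/m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resp}(i)]
Constants are quasi-local, so we may assume $\langle F\rangle=0$. For $K\ge1$ let $\B_K=\B\cup\{x\in\V:R(\gamma_x)\le K\}$.

\emph{Step 1: $F$ vanishes outside $\B_K$.} Let $L=\lceil\la^{-1/2}\rceil$ and $S(z)=|B_L|^{-1}\sum_{w\in B_L}\bar F(z+w)$. We build a flow $J$ in two stages. First send the signed mass $F(x)$ along $\gamma_x$ from each $x\in\V_z$ to $[z]$. Then, for each $w\in B_L$, send the mass $\bar F(z)/|B_L|$ from $[z]$ to $[z+w]$. For this we translate by $z$ a fixed shortest lattice path from $0$ to $w$, and replace each of its bonds by the corresponding detour. By construction,
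\[
 F(x)=\dv J(x)+\sum_{w:\,[w]=x}S(w).
\]
For $x\in Q_z$, the last sum is bounded in absolute value by $S^\sharp(z)$. By Lemma \ref{lem:rules}(v) and (iii), $LS^\sharp\in\Q^1$. Proposition \ref{prop:apriori} gives $\av{S^\sharp}=O(\la^{1/2-\eps})$.

The net mass $j_i(z)$ sent along $\gamma_{z,i}$ is the convolution of $\bar F$ with a kernel that is supported in $B_L$ and has $\ell^1$-norm at most $dL$. So $j_i/L\in\Q^1$ by Lemma \ref{lem:rules}(iv). Every path in use has resistance at most $\nu+K$. Thus \eqref{flow} gives $\Gamma(J/\w)\le L^2b$, where
\[
 b=2\Big(\Big[(\nu+K)\Big(\overline{|F|}+\sum_i|j_i|/L\Big)\Big]^\sharp\Big)^2\in\Q^1 .
\]
By Propositions \ref{prop:spec} and \ref{prop:apriori}, $\av{\dv J}=O(\la L\la^{-\eps})=O(\la^{1/2-\eps})$. Hence $\av F\to0$.

Note that $\langle\one_\B\rangle>0$, because $\B$ is nonempty. It follows that every quasi-local $D$ that vanishes outside $\B_K$ satisfies
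\begin{equation}\label{step1}
 \av{D-\one_\B\langle D\rangle/\langle\one_\B\rangle}\to0,\qquad\text{and so}\qquad\av D\le C|\langle D\rangle|+o(1).
\end{equation}

\emph{Step 2: general $F$.} Let $\delta_K=\PP(\V_0\not\subset\B_K)^{1/16}$, which tends to $0$ as $K\to\infty$. Put $D=|F|\one_{\V\setminus\B_K}$. By H\"older's inequality, $\|\bar D\|_8\le C\delta_K$ for small $\la$, with $C$ independent of $K$. In particular $|\langle F\one_{\B_K}\rangle|\le\langle D\rangle\le C\delta_K$, and \eqref{step1} gives
\[
 \av{F\one_{\B_K}}\le C\delta_K+o(1).
\]
By Lemma \ref{lem:green}(ii), $\av D\le\av{D'}$, where $D'=\one_\B(\bar De^{4\la\rho})^\sharp$. This function is quasi-local and vanishes outside $\B$. By Lemma \ref{lem:rules}(iii), $\langle D'\rangle\le C\|\bar D\|_8\le C\delta_K$ for small $\la$. A second use of \eqref{step1} gives $\av D\le C\delta_K+o(1)$.

Altogether $\limsup_{\la\downarrow0}\av F\le C\delta_K$. Let $K\to\infty$.
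\end{proof}

\section{Proofs of Theorem \ref{thm:resp}(ii) and Theorem \ref{thm:ER}}\label{sec:proof}

By Theorem \ref{thm:resp}(i), $\av\theta\le C$ for small $\la$. Let $f$ be a function on $\V$ with $|\nabla f(x,y)|\le C(1+|y-x|)$. The martingale $f(X_t)-f(X_0)-\int_0^t\LL f(X_s)\,ds$ has variance at most $C\,\Ew\int_0^t\theta(X_s)\,ds=O(t)$. Hence
\begin{equation}\label{dynkin}
 \lim_{t\to\infty}\frac1t\,\Ew\Big|f(X_t)-\int_0^t\LL f(X_s)\,ds\Big|=0 .
\end{equation}
Expanding the exponential in \eqref{gen} gives
\begin{equation}\label{taylor}
 \big|\LL f-\dv(\w\nabla f)-\la\,\Gamma(\nabla f,z_\ell)\big|\le C\la^2\theta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:resp}(ii)]
Fix $\delta>0$. By Proposition \ref{prop:dense} we can write
\[
 \psi=\nabla\chi+\psi_{\rm s}+\psi_{\rm r},
\]
where $\chi$ is bounded and local, $\psi_{\rm s}$ is quasi-local and solenoidal, and $\|\psi_{\rm r}\|\le\delta$. None of these depends on $\la$. The field $\psi_{\rm r}$ is quasi-local, and $\|\Pi\psi-\nabla\chi\|=\|\Pi\psi_{\rm r}\|\le\delta$. We treat the three terms in turn.

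Since $\chi$ is bounded, \eqref{dynkin} gives $\av{\LL\chi}=0$. We combine this with \eqref{taylor} and with Theorem \ref{thm:resp}(i) for $\Gamma(\nabla\chi,z_\ell)$. The result is
\[
 \av{\dv(\w\nabla\chi)+\la(\nabla\chi,z_\ell)/\langle1\rangle}=o(\la).
\]
The second term contributes nothing, since $\dv(\w\psi_{\rm s})=0$. For the third, Theorem \ref{thm:resp}(i) gives $\av{\Gamma(\psi_{\rm r})}\le\delta^2/\langle1\rangle+o(1)$. By Proposition \ref{prop:spec},
\[
 \av{\dv(\w\psi_{\rm r})}\le C\la\delta+o(\la),
\]
with $C$ independent of $\delta$. Consequently,
\[
 \limsup_{\la\downarrow0}\frac1\la\av{\dv(\w\psi)+\la(\Pi\psi,z_\ell)/\langle1\rangle}\le C\delta .
\]
Let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ER}]
Positivity of $\Sigma$ was shown in Proposition \ref{prop:dense}. Let $f(x)=p\cdot x$, so that $\nabla f=z_p$. In \eqref{taylor}, apply Theorem \ref{thm:resp}(ii) to $\dv(\w z_p)$ and Theorem \ref{thm:resp}(i) to $\Gamma(z_p,z_\ell)$. We obtain
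\[
 \av{\LL f-\la\big((z_p,z_\ell)-(\Pi z_p,z_\ell)\big)/\langle1\rangle}=o(\la).
\]
By \eqref{Ahom}, the subtracted constant is $\la\,p\cdot\Sigma\ell$. Now \eqref{dynkin} with $p=e_1,\dots,e_d$ gives \eqref{main}.
\end{proof}

\section{Proofs of Corollaries \ref{cor:perc} and \ref{cor:mott}}\label{sec:cor}

For Bernoulli bond percolation on $\Z^d$ with $d\ge2$ and $p>p_c(d)$, each of the following events has probability at most $Ce^{-ck}$.
\begin{enumerate}
\item[(P1)] The cluster of $0$ is finite but not contained in $B_k$.
\item[(P2)] The infinite cluster does not meet $B_k$.
\item[(P3)] The sites $0$ and $y$ are connected, but not by an open path of length at most $k$. Here $y$ is any fixed site with $C|y|\le k$.
\end{enumerate}
For (P1) see \cite[Chapter 8]{Gri99}. For (P2) and (P3) see \cite{AP96,GM10}.

We also use \cite[Proposition 2.3]{BP07}. Let the conductances be i.i.d.\ with $\PP(\w_e>0)>p_c(d)$, and let $\alpha>0$ be small enough. Then $\PP(\w_e\ge\alpha)>p_c(d)$. Let $\V$ and $\B$ be the infinite clusters of the bonds with $\w_e>0$ and $\w_e\ge\alpha$. Then the following event also has probability at most $Ce^{-ck}$.
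\begin{enumerate}
\item[(P4)] The origin lies in a component of $\V\setminus\B$ of diameter at least $k$.
\end{enumerate}
This statement concerns only the indicators of $\w_e>0$ and $\w_e\ge\alpha$, so it does not depend on the upper tail.

\begin{proof}[Proof of Corollary \ref{cor:perc}]
Let $\xi_z=(\w_{z,z+e_i})_{i\le d}$, and take $\alpha$ and $\B$ as above. Call a bond \emph{strong} if $\w_e\ge\alpha$. All ties below are broken lexicographically. Let $[z]$ be the point of $\B$ closest to $z$, and let $\gamma_{z,i}$ be a shortest strong path from $[z]$ to $[z+e_i]$. For $x\in\B$ the path $\gamma_x$ is trivial. For $x$ in a hole $H$, let $\gamma_x$ follow a shortest path through $H$ to $\partial H$, and then a shortest strong path to $[x]$.

By (P2)--(P4) and a union bound, the following hold except on an event of probability $Ce^{-ck}$:
\begin{itemize}
\item the anchors $[0]$ and $[e_i]$ lie in $B_k$;
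\item the hole containing $0$, if there is one, lies in $B_k$ together with its boundary;
\item any two points of $\B\cap B_k$ are joined by a strong path of length at most $Ck$.
\end{itemize}
So $\rho(0)$ and $\nu(0)$ have exponential tails. This gives Assumption \ref{ass}(c), and (b) holds by hypothesis.

Let $\eta_0$ consist of $\xi_0$ and the data listed in Assumption \ref{ass}(a). By (P1), except on an event of probability $Ce^{-ck}$, a site of $B_{k/2}$ belongs to $\V$ exactly when a path of positive bonds joins it to distance $k/4$. The same holds for $\B$ and strong bonds. Thus $\xi$ and $\xi^k$ give the same sets $\V\cap B_{k/2}$ and $\B\cap B_{k/2}$, except with probability $Ce^{-ck}$. The three properties above, with a small multiple of $k$ in place of $k$, then show that they give the same label, again up to probability $Ce^{-ck}$. This proves (a).

It remains to pass to discrete time. The number $N_t$ of jumps has compensator $\int_0^t\pi^\la(X_s)\,ds$, where $\pi^\la(x)=\sum_y\w_{xy}e^{\la\ell\cdot(y-x)}$ and $|\pi^\la-\pi|\le C\la\theta$. The compensated process has variance $O(t)$. Put $a=\langle\pi\rangle/\langle1\rangle>0$ and fix $\eps\in(0,a/2)$. By Theorem \ref{thm:resp}(i), Theorem \ref{thm:ER} and Markov's inequality, for small $\la$ and all large $t$ the event
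\[
 |N_t/t-a|\le\eps,\qquad|X_t/t-\la\Sigma\ell|\le\eps\la
\]
has quenched probability at least $1/2$. On the other hand, $X_t/N_t=Z_{N_t}/N_t\to v(\la)$ almost surely. Hence $|v(\la)-\la\Sigma\ell/a|\le C\eps\la$. Since $\Sigma/a=\Sigma_{\rm disc}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mott}]
Let $\xi_z$ be the marked configuration in $Q_z$, translated to $Q_0$. Take $\B=\V$, let $[z]$ be the point of $\V$ closest to $z$, and let each nontrivial detour be a single edge. The label consists of $\xi_0$ and the marked points $[0],[e_1],\dots,[e_d]$.

A ball of radius $k$ is empty with probability $e^{-ck^d}$. Hence the label is finitary and $\PP(\rho(0)>k)\le Ce^{-ck^d}$. Since $u$ is bounded, $\nu(0)\le C(1+n(0))e^{2\rho(0)}$. As $d\ge2$, this has moments of all orders. Finally, with $\kappa=1/4$, the variable in Assumption \ref{ass}(b) is at most $Cn(0)\sum_zn(z)e^{-|z|/2}$, which has moments of all orders as well.
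\end{proof}

\end{document}
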